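\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\newcommand{\ms}[1]{\mathsf{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\nn}{\mathbf{n}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Wg}{Wg}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Factorial divergence in lattice Yang--Mills theory]{The factorial divergence of the $1/N$ expansion in lattice Yang--Mills theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

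\begin{document}

\begin{abstract}
We prove that the $1/N$ expansion of the free energy of $\mathrm{U}(N)$ and $\mathrm{SU}(N)$ lattice Yang--Mills theory on $\Z^d$, $d\geq3$, diverges at almost every sufficiently strong coupling. Its genus-$g$ coefficient is at most $C^g(2g)!$ and, along a subsequence, at least $(2g)!^{1-o(1)}$. The Gevrey index is therefore the one expected of a closed string theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Incipit}
Following 't~Hooft \cite{tHo74}, a gauge theory of rank $N$ is expected to behave as a string theory with coupling $1/N$, in which surfaces of genus $g$ contribute at order $N^{-2g}$. A hallmark of closed strings is that these contributions grow like $(2g)!$ \cite{She91}. Wilson's lattice model \cite{Wil74} at strong coupling is a setting where this prediction can be tested rigorously in any dimension. Does its $1/N$ expansion diverge, and at which rate?

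The question goes back to de~Wit and 't~Hooft \cite{dWtH77}. They found poles at integer values of $N$ in the group integrals entering the strong coupling series, and inferred that the expansion does not converge. Poles of individual integrals do not decide the matter for the free energy, which is a signed sum of many such integrals. In dimension two all poles cancel, and every correction of positive genus vanishes \cite{GW80,Gol80}.

The mathematical literature has concentrated on the existence of the expansion. Chatterjee \cite{Cha19} obtained the leading order for $\mathrm{SO}(N)$. Chatterjee--Jafarov \cite{CJ16} obtained all orders, in a range of couplings depending on the order, and Jafarov \cite{Jaf16} treated $\mathrm{SU}(N)$. For integrals over a fixed number of unitary matrices the expansion is due to Guionnet--Novak \cite{GN15}, and Buc-d'Alch\'e \cite{Buc23} made the range of couplings independent of the genus. Lemoine \cite{Lem26} recently established an all-order expansion for the heat-kernel action on $\Z^d$. To our knowledge, neither the divergence nor the growth rate has been established on $\Z^d$ for any $d\geq3$.

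For topological recursion, Borot, Eynard and Giacchetto \cite{BEG24} proved a $(2g)!$ upper bound by dominating the recursion, term by term, with a solvable recursion having positive coefficients. Their theorem does not apply to lattice gauge theory in dimension $d\geq3$, for which no spectral curve is known. We show that their comparison principle does apply, and combine it with an analysis of the outermost de~Wit--'t~Hooft poles to answer both questions.

\subsection{Main results}
Let $d\geq2$, $L\geq5$, and let $G$ be $\mathrm{U}(N)$ or $\mathrm{SU}(N)$. Attach a matrix $U_e\in G$ to each oriented edge of the torus $(\Z/L\Z)^d$, with $U_{e^{-1}}=U_e^{-1}$, and write $U_\gamma$ for the ordered product along a path $\gamma$. A \emph{face} is a unit square, and a \emph{plaquette} is an oriented face. For real $\beta$, the partition function and the free energy are
\begin{equation}\label{eq:Z}
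Z_{N,L}(\beta)\coloneqq\int\exp\Big(N\beta\sum_{p}\Tr U_p\Big)\dd U\,,
\qquad
f_N(\beta)\coloneqq\lim_{L\to\infty}\frac{\log Z_{N,L}(\beta)}{N^2L^d}\,.
\end{equation}
The sum runs over plaquettes and $\dd U$ is the product Haar measure. The limit exists, as for any bounded translation-invariant interaction of finite range.

\begin{mainthm}
There exist $\beta_0,\ms{S},\ms{A}>0$ depending only on $d$, and holomorphic functions $(F_g)_{g\geq0}$ on the disc $|\beta|<\beta_0$, the same for both groups, with the following properties.
\begin{enumerate}
\item For all $g,h\geq0$ and $N\geq2$, with $\beta$ real in the second inequality,
\begin{equation}\label{eq:main:up}
|F_g(\beta)|\leq\ms{S}\,\frac{(2g)!}{\ms{A}^{2g}}\,,
\qquad\quad
\bigg|f_N(\beta)-\sum_{g<h}\frac{F_g(\beta)}{N^{2g}}\bigg|\leq\ms{S}\,\frac{(2h)!}{(\ms{A}N)^{2h}}\,.
\end{equation}
\item Let $d\geq3$. For every $\beta$ in the disc outside a polar set, there exists $\kappa>0$ such that
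\begin{equation}\label{eq:main:low}
|F_g(\beta)|\geq\frac{(2g)!}{(\log g)^{\kappa g}}\qquad\text{for infinitely many }g\,.
\end{equation}
For such $\beta$, the series $\sum_gF_g(\beta)N^{-2g}$ diverges for every $N$, and
\[
\limsup_{g\to\infty}\frac{\log|F_g(\beta)|}{\log\,(2g)!}=1\,.
\]
\end{enumerate}
\end{mainthm}

A polar set is a set of zero logarithmic capacity. It has Hausdorff dimension zero, so part (2) covers almost every real coupling in the disc. The two parts are proved as Corollary~\ref{cor:free} and Theorem~\ref{thm:lower}. The upper bounds extend to all products of Wilson loops, uniformly in the volume (Theorem~\ref{thm:loops}). The lower bound also holds for the Wilson loop around a plaquette.

Behind the divergence lies an exact statement. For $d\geq3$ and $m\geq2$, the coefficient of $\beta^{6m}$ in the free energy agrees for large $N$ with a rational function. Its outermost poles are at $N=\pm(m-1)$ and have order exactly four (Proposition~\ref{prop:pole}).

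\subsection{Proof strategy}
The coefficient of $\beta^kN^{-2g}$ in a Wilson loop expectation, which we call an \emph{amplitude}, is determined by the loop equations (Section~\ref{sec:loops}). As in \cite{BEG24}, we discard the signs and compare with a positive model. The role played there by the Painlev\'e~I curve is played here by the Laguerre ensemble, with a matrix size proportional to $k$. This bounds the amplitudes by $C^{k+g}k^{2g}$ (Section~\ref{sec:compare}), and summation over $k$ produces $(2g)!$.

For the lower bound, the positive model is the gauge theory on the boundary of a single cube. An isoperimetric inequality and its equality case show that only single cubes contribute to the outermost pole at order $\beta^{6m}$. Their contribution is a positive combination of fourth powers, so it cannot cancel. This forces one amplitude of controlled genus to be large (Section~\ref{sec:poles}).

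The amplitudes of a given genus could still cancel in the sum over $k$. Here the upper bound is used a second time: it makes the normalised logarithms of the $|F_g|$ a family of negative subharmonic functions, which confines such cancellations to a polar set (Section~\ref{sec:proof}).

\subsection{Comments}
The theorem determines the Gevrey index but not the exponential growth rate. We expect that the power of $\log g$ in \eqref{eq:main:low} can be replaced by an exponential, and that $\beta=0$ is the only exceptional small real coupling. We prove neither statement. The constants are explicit and far from optimal.

Besides the comparison principle of \cite{BEG24}, several ingredients have precedents. Catalan numbers, which are the limits of the Laguerre moments for large matrix size, serve as majorants in \cite{Cha19}. The difficulty caused by the joining of loops at finite $N$ is addressed by a truncation in \cite{CNS25}. The expansion of Section~\ref{sec:weights} is a regrouping of the classical character expansion \cite{DZ83}. Pole multiplicities are counted as in the polynomial method for Haar unitaries \cite{MdlS24}.

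\section{Lattice Yang--Mills theory: loops and amplitudes}\label{sec:loops}

\subsection{Loop equations}
\begin{definition}
A \emph{loop} is a non-empty closed path without backtracks, including at its base point. A \emph{string} is a possibly empty tuple $s=(\gamma_1,\dots,\gamma_n)$ of loops. We set
\[
|s|\coloneqq\sum_i|\gamma_i|\,,\qquad
\iota(s)\coloneqq\sum_i\big(|\gamma_i|-1\big)\,,\qquad
W_s\coloneqq\prod_i\frac{\Tr U_{\gamma_i}}{N}\,,
\]
where $|\gamma|$ is the number of edges. We denote by $\langle\cdot\rangle$ the expectation in the model \eqref{eq:Z}.
\end{definition}

Loops have length at least four. Any tuple of closed paths \emph{reduces} to a string by erasing backtracks and discarding empty paths. This does not change $W_s$. Functions of strings are evaluated on such tuples after reduction.

Let $s$ be non-empty and let $e$ be the first edge of $\gamma_1$. A \emph{cut} $c$ of a loop $\gamma$ is a position between two cyclically consecutive edges which lies just before an occurrence of $e$, or just after an occurrence of $e^{-1}$. We set $\epsilon_c=1$ in the first case and $\epsilon_c=-1$ in the second. The two cases exclude each other, as there are no backtracks. Let $\gamma^c$ be the loop $\gamma$ read from $c$, and let $q(s)$ be the sum of $\epsilon_c$ over all cuts of all loops of $s$. Each cut of $\gamma_1$ other than its base point $c_0$ divides it into two closed paths, $\gamma_1=\gamma_c'\gamma_c''$.

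For a function $\varphi$ of strings, define the splitting, joining and deformation operators by
\begin{align*}
\mc{S}\varphi(s)&\coloneqq-\sum_{c\in\gamma_1,\ c\neq c_0}\epsilon_c\,\varphi(\gamma_c',\gamma_c'',\gamma_2,\dots,\gamma_n)\,,\\
\mc{J}\varphi(s)&\coloneqq q(s)\varphi(s)-\sum_{i=2}^n\sum_{c\in\gamma_i}\epsilon_c\,\varphi(\gamma_1\gamma_i^c,\gamma_2,\dots,\widehat{\gamma_i},\dots,\gamma_n)\,,\\
\mc{D}\varphi(s)&\coloneqq\sum_p\sum_{c\in p}\epsilon_c\Big(\varphi(\gamma_1,\dots,\gamma_n,p^c)-\varphi(\gamma_1p^c,\gamma_2,\dots,\gamma_n)\Big)\,.
\end{align*}
Exactly $4(d-1)$ plaquettes have a cut, and each has only one. The next lemma is the finite-$N$ Makeenko--Migdal equation \cite{MM79,Cha19,Jaf16}, written in a form common to both groups.

\begin{lemma}\label{lem:MM}
The function $\varphi(s)=\langle W_s\rangle$ satisfies $\varphi=\mc{S}\varphi+N^{-2}\mc{J}\varphi+\beta\,\mc{D}\varphi$ on non-empty strings.
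\end{lemma}

\begin{proof}
Let $\partial_X$ be the derivative along $U_e\mapsto\exp(tX)U_e$. It acts on a word by inserting $\epsilon_cX$ at each cut in turn. For both groups, invariance of the Haar measure and complex linearity give $\int\partial_X(\cdot)\,\dd U=0$ when $\Tr X=0$. With $E_{ij}$ the elementary matrices, we can write
\begin{equation}\label{eq:casimir}
\sum_{i,j}E_{ji}\otimes E_{ij}-\frac1N\,\mathrm{Id}\otimes\mathrm{Id}=\sum_aY_a\otimes X_a
\end{equation}
with all $X_a$ traceless. Hence
\[
\sum_a\int\partial_{X_a}\Big(\Tr(Y_aU_{\gamma_1})\,W_{(\gamma_2,\dots,\gamma_n)}\,\ee^{N\beta\sum_p\Tr U_p}\Big)\dd U=0\,.
\]
We divide by $N^2Z_{N,L}$, and use the identities
\[
\sum_{i,j}E_{ji}AE_{ij}=\Tr(A)\,\mathrm{Id}\,,\qquad\sum_{i,j}\Tr(E_{ji}A)\Tr(E_{ij}B)=\Tr(AB)\,.
\]
From the first term of \eqref{eq:casimir}, the cut $c_0$ contributes $\langle W_s\rangle$. The remaining cuts of $\gamma_1$, those of the other loops, and those of the plaquettes contribute the split, joined and deformed strings, with coefficients $\epsilon_c$, $N^{-2}\epsilon_c$ and $\beta\epsilon_c$ respectively. The second term of \eqref{eq:casimir} contributes $-N^{-2}q(s)\langle W_s\rangle-\beta\sum_p\sum_{c\in p}\epsilon_c\langle W_sW_p\rangle$. Solving for the contribution of $c_0$ gives the claim.
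\end{proof}

\subsection{Amplitudes and free energies}
\begin{definition}
The \emph{amplitudes} $w_{k,g}(s)$, for $k,g\geq0$, are defined by $w_{k,g}(\emptyset)=\delta_{k,0}\delta_{g,0}$ and, on non-empty strings, by
\begin{equation}\label{eq:rec}
w_{k,g}=\mc{S}w_{k,g}+\mc{J}w_{k,g-1}+\mc{D}w_{k-1,g}\,.
\end{equation}
Terms with a negative index are zero.
\end{definition}

Splitting strictly decreases $\iota$, so \eqref{eq:rec} is a recursion on $(k+g,\iota(s))$ in lexicographic order. We will see in Proposition~\ref{prop:finiteN} that the amplitudes are the expansion coefficients of $\langle W_s\rangle$. In particular, they take the same value on all plaquettes.

The computation of $w_{k,g}(p)$ involves at most $k$ successive deformations, so it takes place in a neighbourhood of $p$ whose size depends only on $k$. For $L$ large in terms of $k$, the numbers
\begin{equation}\label{eq:Fkg}
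F_{k,g}\coloneqq\frac{d(d-1)}{k}\,w_{k-1,g}(p)\,,\qquad k\geq1,\ g\geq0\,,
\end{equation}
are thus independent of $L$. We define $F_g(\beta)\coloneqq\sum_{k\geq1}F_{k,g}\beta^k$. The normalisation comes from
\begin{equation}\label{eq:deriv}
\frac{\dd}{\dd\beta}\,\frac{\log Z_{N,L}(\beta)}{N^2L^d}=d(d-1)\langle W_p\rangle\,.
\end{equation}

\section{Comparing loop equations and amplitudes}\label{sec:compare}

\subsection{The Laguerre model}
Let $Y$ be an $M\times M$ matrix of independent centred complex Gaussians of variance $1/M$, and let $X=YY^*$. For $\ell=(\ell_1,\dots,\ell_n)\in\Z_{\geq0}^n$, with sum $|\ell|$, set
\[
\mu_M(\ell)\coloneqq\E\bigg[\prod_{i=1}^n\frac{\Tr X^{\ell_i}}{M}\bigg]\,.
\]
These numbers are non-negative, symmetric, and unchanged by deleting zero entries. Gaussian integration by parts in one factor $Y$ of the first trace gives
\begin{equation}\label{eq:Lag}
\mu_M(\ell_1+1,\ell_2,\dots)=\sum_{a=0}^{\ell_1}\mu_M(a,\ell_1-a,\ell_2,\dots)+\frac1{M^2}\sum_{i=2}^n\ell_i\,\mu_M(\ell_1+\ell_i,\ell_2,\dots,\widehat{\ell_i},\dots)\,.
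\end{equation}
The right-hand side contains every splitting and every joining, with a positive sign.

\begin{lemma}\label{lem:Lag}
The function $\mu_M$ is non-decreasing in each variable and at least $1$. With $K\coloneqq3601$, we have
\[
\mu_M(\ell_1+1,\ell_2,\dots,\ell_n)\leq K\mu_M(\ell)\qquad\text{whenever }|\ell|<M\,.
\]
\end{lemma}

\begin{proof}
Keeping only the term $a=0$ in \eqref{eq:Lag} proves monotonicity, and hence $\mu_M\geq1$.

The unit sphere of $\C^M$ has a $\frac12$-net with at most $5^{2M}$ points, and $\|X\|\leq4\max_v|Yv|^2$ for $v$ in this net. Each $M|Yv|^2$ is a Gamma variable of shape $M$, so $\E|Yv|^{4M}=\prod_{i=0}^{2M-1}(1+i/M)\leq3^{2M}$. Thus $\E\|X\|^{2M}\leq60^{2M}=3600^M$.

On the event $\|X\|\leq3600$ we use $\Tr X^{\ell_1+1}\leq3600\Tr X^{\ell_1}$. On its complement, the product of normalised traces is at most $\|X\|^M\leq3600^{-M}\|X\|^{2M}$. Altogether $\mu_M(\ell_1+1,\ell_2,\dots)\leq3600\,\mu_M(\ell)+1\leq K\mu_M(\ell)$.
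\end{proof}

\subsection{Upper bounds}
We fix the constants and the weight
\[
R\coloneqq4K\,,\qquad Q\coloneqq RK\,,\qquad\beta_1\coloneqq\frac1{16\,d\,Q^4}\,,\qquad
\omega_M(s)\coloneqq R^{\iota(s)}\mu_M\big(|\gamma_1|,\dots,|\gamma_n|\big)\,.
\]
By Lemma~\ref{lem:Lag}, we have $1\leq\omega_M(s)\leq Q^{|s|}$ for $|s|\leq M$. Let $|\mc{S}|,|\mc{J}|,|\mc{D}|$ be the operators obtained by replacing the coefficient of each term with its absolute value.

\begin{lemma}\label{lem:super}
For a non-empty string $s$ we have
\begin{align*}
|\mc{S}|\omega_M(s)+(RM)^{-2}|\mc{J}|\omega_M(s)&\leq\tfrac12\,\omega_M(s)&&\text{if }|s|<M\,,\\
\beta_1|\mc{D}|\omega_M(s)&\leq\tfrac12\,\omega_M(s)&&\text{if }|s|+4\leq M\,.
\end{align*}
\end{lemma}

\begin{proof}
Reduction increases neither $\iota$ nor $\mu_M$, so we may use the lengths before reduction. Put $\ell_i=|\gamma_i|$. Each pair of lengths $(a,\ell_1-a)$ arises from at most one splitting, which lowers $\iota$ by one. There are at most $\ell_i$ joinings with $\gamma_i$, and they raise $\iota$ by one. By \eqref{eq:Lag} and Lemma~\ref{lem:Lag}, the splittings and joinings contribute to the first line at most
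\[
R^{\iota(s)-1}\mu_M(\ell_1+1,\ell_2,\dots,\ell_n)\leq\frac KR\,\omega_M(s)=\frac14\,\omega_M(s)\,.
\]
The remaining term has coefficient $|q(s)|(RM)^{-2}\leq R^{-2}\leq\frac14$. In the second line there are $8(d-1)$ terms, each of weight at most $R^4K^4\omega_M(s)$.
\end{proof}

\begin{corollary}[Upper bound by Laguerre moments]\label{cor:ampl}
If $|s|+4k<M$, then $|w_{k,g}(s)|\leq\beta_1^{-k}(RM)^{2g}\omega_M(s)$ for every $g\geq0$. In particular, with $M_k\coloneqq|s|+4k+1$,
\begin{equation}\label{eq:ampl}
|w_{k,g}(s)|\leq Q^{|s|}\,\beta_1^{-k}\,(RM_k)^{2g}\,.
\end{equation}
\end{corollary}

\begin{proof}
We fix $M$ and use induction on $(k+g,\iota(s))$. The claim holds for the empty string. The operators $\mc{S}$ and $\mc{J}$ do not increase the length, while $\mc{D}$ increases it by at most four. Hence the induction hypothesis applies to every term on the right of \eqref{eq:rec}, and
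\[
|w_{k,g}(s)|\leq\beta_1^{-k}(RM)^{2g}\Big(|\mc{S}|+(RM)^{-2}|\mc{J}|+\delta_{k\geq1}\beta_1|\mc{D}|\Big)\omega_M(s)\,.
\]
We conclude with Lemma~\ref{lem:super}.
\end{proof}

The same comparison controls the theory at finite $N$.

\begin{proposition}\label{prop:finiteN}
Let $\beta$ be real and assume $|s|+4k<M<N/R$. Then
\[
r_k(s)\coloneqq\langle W_s\rangle-\sum_{i<k}\beta^i\sum_{g\geq0}\frac{w_{i,g}(s)}{N^{2g}}
\qquad\text{satisfies}\qquad
|r_k(s)|\leq\Big(\frac{|\beta|}{\beta_1}\Big)^k\omega_M(s)\,.
\]
\end{proposition}

\begin{proof}
The sums over $g$ converge by Corollary~\ref{cor:ampl}. Let $\rho_k$ be the maximum of $|r_k|/\omega_M$ over the finitely many strings with $|s|+4k<M$. Since $|W_s|\leq1$, we have $\rho_0\leq1$. For $k\geq1$ we have $r_k(\emptyset)=0$, while Lemma~\ref{lem:MM} and \eqref{eq:rec} give
\[
r_k=(\mc{S}+N^{-2}\mc{J})\,r_k+\beta\,\mc{D}r_{k-1}
\]
on non-empty strings. Lemma~\ref{lem:super} yields $\rho_k\leq\frac12\rho_k+\frac{|\beta|}{2\beta_1}\rho_{k-1}$, and the claim follows by induction.
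\end{proof}

Thus, for $N$ large in terms of $k$ and $s$, the $k$-th Taylor coefficient of $\langle W_s\rangle$ at $\beta=0$ is $\sum_gw_{k,g}(s)N^{-2g}$. By \eqref{eq:Fkg} and \eqref{eq:deriv}, for $L$ and $N$ large in terms of $k$,
\begin{equation}\label{eq:ak}
a_k(N)\coloneqq\sum_{g\geq0}\frac{F_{k,g}}{N^{2g}}=\frac{[\beta^k]\log Z_{N,L}(\beta)}{N^2L^d}\,.
\end{equation}

\section{Poles of the strong coupling coefficients}\label{sec:poles}

Since $a_k$ is the same for both groups, we take $G=\mathrm{U}(N)$ in this section. A function of $N$ which agrees with a rational function for all large integers is identified with that rational function.

\subsection{From the partition function to face weights}\label{sec:weights}
We use two known facts about a Haar unitary matrix $U$. The first is the Weingarten formula \cite{CS06}. A monomial with different numbers of entries of $U$ and $\overline U$ has zero integral, and for $N\geq m$
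\begin{equation}\label{eq:Wg}
\begin{gathered}
\int\prod_{a=1}^mU_{i_aj_a}\overline{U_{i'_aj'_a}}\,\dd U=\sum_{\sigma,\tau\in\mathfrak{S}_m}\Wg_m(\tau\sigma^{-1})\prod_{a=1}^m\delta_{i_a,i'_{\sigma(a)}}\delta_{j_a,j'_{\tau(a)}}\,,\\
\Wg_m(\sigma)=\frac1{m!}\sum_{\lambda\vdash m}\frac{\chi^\lambda(\mathrm{id})\,\chi^\lambda(\sigma)}{\prod_{(a,b)\in\lambda}(N+b-a)}\,,
\end{gathered}
\end{equation}
where the $\chi^\lambda$ are the irreducible characters of $\mathfrak{S}_m$. A partition with $t$ boxes on the diagonal $a-b=i$ contains a rectangle of area $t(t+|i|)$. Therefore the poles of $\Wg_m$ are integers, and
\begin{equation}\label{eq:mult}
\text{the order of the pole of }\Wg_m\text{ at }N=i\text{ is at most }\frac{m}{|i|+1}\,.
\end{equation}
In particular, they satisfy $|i|\leq m-1$.

The second fact is the Diaconis--Shahshahani theorem \cite{DS94,DE01}. Any fixed joint moment of the variables $\Tr U^a$, $a\geq1$, and their conjugates equals, for $N$ large enough, the same moment of $\sqrt a\,\xi_a$, where the $\xi_a$ are independent standard complex Gaussians.

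Define Hermite polynomials by $\ee^{ty-t^2}=\sum_nH_n(y)t^n$. They are orthogonal for the centred real Gaussian of variance $2$, and $H_n$ has leading term $y^n/n!$. For a face $P$ with either orientation $p$, put $y_P=\Tr U_p+\Tr U_p^{-1}$. As power series in $\beta$,
\begin{equation}\label{eq:Hermite}
\ee^{-\binom d2L^dN^2\beta^2}Z_{N,L}(\beta)=\sum_{\nn}(N\beta)^{|\nn|}I_\nn(N)\,,\qquad
I_\nn(N)\coloneqq\int\prod_PH_{\nn(P)}(y_P)\,\dd U\,.
\end{equation}
The sum runs over \emph{weights}, that is, maps $\nn$ from faces to $\Z_{\geq0}$, and $|\nn|=\sum_P\nn(P)$.

\begin{definition}
The \emph{load} of an unoriented edge $e$ is $\nn(e)\coloneqq\sum_{P\ni e}\nn(P)$. A weight is \emph{admissible} if, for every face $P$ and every edge $e$ of $P$,
\[
\nn(P)\leq\sum_{P'\ni e,\ P'\neq P}\nn(P')\,.
\]
\end{definition}

\begin{lemma}\label{lem:rational}
The function $I_\nn$ is rational, and it vanishes unless $\nn$ is admissible. Its poles are integers $i$ with $|i|\leq\frac12\max_e\nn(e)-1$. The order of the pole at $i$ is at most $2|\nn|/(|i|+1)$.
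\end{lemma}

\begin{proof}
We expand the Hermite polynomials and apply \eqref{eq:Wg} at each edge. This writes $I_\nn$ as a linear combination, with constant coefficients, of terms $N^a\prod_e\Wg_{m_e}(\sigma_e)$ with $a\geq0$ and $m_e\leq\nn(e)/2$. Since $\sum_e\nn(e)=4|\nn|$, the statements on poles follow from \eqref{eq:mult}.

Suppose admissibility fails at $(P,e)$, and put $n=\nn(P)$. Freeze all matrices except $U_e$, and take $U=U_p$ as the new Haar variable. The product over the faces other than $P$ is a polynomial $\Phi(U)$ of degree less than $n$ in the entries of $U$ and $U^{-1}$. As $H_n(y_P)$ is a class function, we may replace $\Phi$ with its average over conjugation. By \eqref{eq:Wg}, this average is a linear combination of products $\prod_i\Tr U^{a_i}$ with $\sum_i|a_i|<n$.

For $N$ large in terms of $n$, we may pass to Gaussian variables. Then $y_P$ becomes $\xi_1+\overline{\xi_1}$, which has variance $2$ and is independent of $\xi_1-\overline{\xi_1}$ and of $(\xi_a)_{a\geq2}$. Each of the above products has degree less than $n$ in this variable, so it is orthogonal to $H_n(y_P)$.
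\end{proof}

\subsection{An isoperimetric inequality}
For a three-dimensional unit cube $\Gamma$, let $\mathbf{1}_\Gamma$ be the weight equal to $1$ on its six faces and to $0$ elsewhere.

\begin{lemma}\label{lem:iso}
If $\nn$ is admissible, then $|\nn|\geq3\,\nn(e)$ for every edge $e$. If equality holds, then $\nn=\sum_{\Gamma\ni e}c_\Gamma\mathbf{1}_\Gamma$ for some non-negative integers $c_\Gamma$.
\end{lemma}

\begin{proof}
We may assume $e=[0,u]$, with $u$ the first basis vector. Let $v,v'$ range over the $2(d-1)$ unit lattice vectors orthogonal to $u$. The faces containing $e$ are the squares $A_v$ spanned by $u,v$ at $0$. Their total weight is $\nn(e)$. The other edges of $A_v$ are $[v,v+u]$, $[0,v]$ and $[u,u+v]$. We apply admissibility to $A_v$ at each of them and sum over $v$.
\begin{itemize}
\item The other faces containing $[v,v+u]$ are the squares $B_{v,v'}$ spanned by $u,v'$ at $v$, with $v'\neq-v$. They are pairwise distinct as $(v,v')$ varies, because $v+v'$ is not a unit vector. Their total weight is therefore at least $\nn(e)$.
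\item The other faces containing $[0,v]$ are the square spanned by $v,-u$ at $0$, and the squares $C_{v,v'}=C_{v',v}$ spanned by $v,v'$ at $0$, with $v'\perp v$. The former contains one edge of the form $[0,v]$, and each of the latter contains two. The total weight of this family is therefore at least $\nn(e)/2$.
\item Symmetrically, the edges $[u,u+v]$ give a family of total weight at least $\nn(e)/2$. We write $C'_{v,v'}=u+C_{v,v'}$.
\end{itemize}
These three families and the family $(A_v)$ are pairwise disjoint, which proves the inequality.

Assume equality. Then $\nn$ is supported on faces of types $A,B,C,C'$, and $\nn(A_v)=\sum_{v'\perp v}\nn(C_{v,v'})$ for every $v$. Among the faces of these types, the edge $[v,2v]$ lies only in $B_{v,v}$, so $\nn(B_{v,v})=0$ by admissibility. For $v'\perp v$, the edge $[v,v+v']$ lies only in $B_{v,v'}$ and $C_{v,v'}$, so these two faces have the same weight. Likewise $\nn(B_{v,v'})=\nn(C'_{v,v'})$. The cube $\Gamma$ spanned by $u,v,v'$ has faces $A_v$, $A_{v'}$, $B_{v,v'}$, $B_{v',v}$, $C_{v,v'}$, $C'_{v,v'}$. The claim follows with $c_\Gamma=\nn(C_{v,v'})$.
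\end{proof}

\begin{corollary}\label{cor:onlycubes}
The poles $i$ of $I_\nn$ satisfy $|i|\leq|\nn|/6-1$. If $m\geq2$, $|\nn|=6m$ and $I_\nn$ has a pole at $N=m-1$, then $\nn=m\mathbf{1}_\Gamma$ for a single cube $\Gamma$.
\end{corollary}

\begin{proof}
The first claim follows from Lemmata~\ref{lem:rational} and~\ref{lem:iso}. In the situation of the second claim, $\nn$ is admissible, all loads are at most $2m$, and some load equals $2m$. Call the edges of load $2m$ \emph{heavy}. By Lemma~\ref{lem:iso}, $\nn=\sum c_\Gamma\mathbf{1}_\Gamma$ with $\sum c_\Gamma=m$. An edge $e$ has load $2\sum_{\Gamma\ni e}c_\Gamma$, so it is heavy exactly when it lies in every cube with $c_\Gamma>0$.

Suppose that two distinct cubes occur. Then all heavy edges lie on a single face. By gauge invariance, we may set the matrices on three edges of that face equal to the identity. Let $U$ be the matrix on the fourth edge. We first integrate over all the remaining edges, none of which is heavy. By \eqref{eq:Wg}, the result is a linear combination of products of traces $\Tr U^a$, $a\neq0$. Its coefficients are polynomials in $N$ and in Weingarten functions $\Wg_{m'}$ with $m'\leq m-1$, so they are regular at $N=m-1$. By the Diaconis--Shahshahani theorem, the integral over $U$ of each product of traces is a constant. Thus $I_\nn$ is regular at $m-1$, a contradiction.
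\end{proof}

\subsection{The cube case}
\begin{lemma}\label{lem:cube}
For $m\geq2$, the function $I_{m\mathbf{1}_\Gamma}$ has a pole of order exactly four at $N=m-1$. Its leading coefficient is at least $m^4/(m!)^6$.
\end{lemma}

\begin{proof}
Let $V=\C^N$. For $N\geq a+b$, the irreducible constituents of $V^{\otimes a}\otimes(V^*)^{\otimes b}$ are indexed by pairs of partitions. Their multiplicities are independent of $N$, and their dimensions are polynomials in $N$ \cite{Koi89}. Hence, for large $N$, we have a finite decomposition into irreducible characters
\[
H_m(\Tr U+\Tr U^{-1})=\sum_\pi h_\pi\,\chi_\pi(U)\,,
\]
where the $h_\pi$ are real and independent of $N$, and $d_\pi(N)=\chi_\pi(\mathrm{Id})$ is a non-zero real polynomial. Among the monomials $(\Tr U)^a(\Tr U^{-1})^b$ with $a+b\leq m$, only $(\Tr U)^m$ has the central character of $\bigwedge^mV$, and it contains this representation once. So $\pi=\bigwedge^mV$ has $h_\pi=1/m!$ and $d_\pi=\binom Nm$.

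Orient the six faces coherently and fix a spanning tree of the cube, which has seven edges. As in \cite{Mig75}, we integrate over the five other edges using Schur orthogonality:
\[
\int\chi_\pi(AU)\,\chi_{\pi'}(U^{-1}B)\,\dd U=\delta_{\pi,\pi'}\,\frac{\chi_\pi(AB)}{d_\pi}\,.
\]
These five edges are dual to a spanning tree of the dual graph, so each integration merges two distinct regions. The boundary of the final region runs around the spanning tree and has trivial holonomy. Therefore
\begin{equation}\label{eq:cube}
I_{m\mathbf{1}_\Gamma}(N)=\sum_\pi\frac{h_\pi^6}{d_\pi(N)^4}\,.
\end{equation}
At $N=m-1$, each non-zero term has a pole order divisible by four (possibly zero) and a positive leading coefficient. There is no cancellation at top order, so the pole order of the sum is divisible by four. The term $\bigwedge^mV$ is equivalent to $m^4(m!)^{-6}(N-m+1)^{-4}$, so the order is at least four.

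On the other hand, setting the matrices on the spanning tree equal to the identity leaves five Haar integrations. By \eqref{eq:mult}, each contributes at most a simple pole at $m-1$. The order is thus at most five, hence exactly four. Positivity gives the bound on the leading coefficient.
\end{proof}

\begin{proposition}\label{prop:pole}
Let $d\geq3$, $m\geq2$, $k=6m$ and $j=m-1$. Then $a_k$ is an even rational function whose poles are integers $i$ with $|i|\leq j$. The order of the pole is at most $2k/(|i|+1)$ for $i\neq0$, and at most $2k+2$ for $i=0$. At $N=j$ the order is exactly four, and
\[
\lim_{N\to j}\,(N-j)^4a_k(N)\geq\frac{j^4}{m^2}\,.
\]
\end{proposition}

\begin{proof}
Fix $L$ large and put $z_l=N^l\sum_{|\nn|=l}I_\nn$. By \eqref{eq:ak} and \eqref{eq:Hermite}, the function $N^2L^da_k$ equals $z_k$ plus a linear combination of products $z_{l_1}\cdots z_{l_r}$ with $r\geq2$, $l_a\geq1$ and $l_1+\dots+l_r=k$. Rationality, the location of the poles and the bounds on their orders follow from Lemma~\ref{lem:rational} and Corollary~\ref{cor:onlycubes}. The function is even because its expansion \eqref{eq:ak} at infinity is even.

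By Corollary~\ref{cor:onlycubes}, the $z_l$ with $l<k$ are regular at $j$, and the pole of $z_k$ comes only from the $\binom d3L^d$ weights $m\mathbf{1}_\Gamma$. By Lemma~\ref{lem:cube}, the pole of $a_k$ has order four and leading coefficient at least $j^{6m-2}m^4/(m!)^6$. We conclude with $m!\leq m\,j^j$.
\end{proof}

\subsection{Lower bound on the amplitudes}
The pole at $j$ governs $F_{k,g}$ as $g\to\infty$ with $k$ fixed. We need to detect it at a genus not much larger than $k$.

\begin{proposition}\label{prop:lower}
Let $d\geq3$, $m\geq3$ and $k=6m$. There exists $g$ with $k<g\leq3k\log k$ such that
\[
|F_{k,g}|\geq\ee^{-5k}\,(k/9)^{2g}\,.
\]
\end{proposition}

\begin{proof}
Let $j=m-1$. By Proposition~\ref{prop:pole}, the series $\tilde a(x)=\sum_gF_{k,g}x^g$ is a rational function of $x=N^{-2}$, and it is $O(x^{k+1})$ at infinity. Consider the polynomial
\[
T(x)=\sum_{r=0}^DT_rx^r\coloneqq(1-j^2x)^3\prod_{i=1}^{j-1}(1-i^2x)^{\nu_i}\,,\qquad\nu_i\coloneqq\Big\lfloor\frac{2k}{i+1}\Big\rfloor\,.
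\]
Its degree is $D\leq3+2k\log j$. The only finite pole of $T\tilde a$ is a simple pole at $x=j^{-2}$. So $T\tilde a$ is the sum of $c/(1-j^2x)$ and a polynomial of degree at most $D+k+1$. As $1-j^2x\sim2(N-j)/j$ when $N\to j$, Proposition~\ref{prop:pole} gives
\[
c\geq\frac{16}{m^2}\prod_{i=1}^{j-1}\big(1-t_i^2\big)^{\nu_i}\,,\qquad t_i\coloneqq\frac ij\,.
\]
Put $g_*=D+k+2$, which is at most $3k\log k$. The coefficient of $x^{g_*}$ in $T\tilde a$ is $\sum_rT_rF_{k,g_*-r}=c\,j^{2g_*}$. Moreover $\sum_r|T_r|j^{-2r}=8\prod_i(1+t_i^2)^{\nu_i}$. Hence
\[
\max_{k+2\leq g\leq g_*}\frac{|F_{k,g}|}{j^{2g}}
\geq\frac2{m^2}\prod_{i=1}^{j-1}\bigg(\frac{1-t_i^2}{1+t_i^2}\bigg)^{\nu_i}
\geq\frac2{m^2}\prod_{i=1}^{j-1}\big(1-t_i^2\big)^{4k/i}\,.
\]
The function $t\mapsto-t^{-1}\log(1-t^2)$ is positive and increasing on $(0,1)$, so
\[
\sum_{i=1}^{j-1}\frac{-\log(1-t_i^2)}{i}\leq\int_0^1\frac{-\log(1-t^2)}{t}\,\dd t=\frac{\pi^2}{12}<1\,.
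\]
The maximum is therefore at least $2m^{-2}\ee^{-4k}\geq\ee^{-5k}$. Finally, $j\geq k/9$ since $m\geq3$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We set
\[
\beta_0\coloneqq\frac{\beta_1}{2\ee^4}\,,\qquad\ms{A}\coloneqq\frac1{2R}\,,\qquad\ms{B}\coloneqq3\ee\,Q\,,\qquad\ms{S}\coloneqq d^2\,\ms{B}^4\,.
\]

\subsection{Wilson loops}
\begin{theorem}\label{thm:loops}
Let $d\geq2$, $L\geq5$, and let $s$ be a non-empty string. For $|\beta|\leq\beta_0$, the series $w_g(s;\beta)\coloneqq\sum_kw_{k,g}(s)\beta^k$ converge. For all $g,h\geq0$ and $N\geq2$, with $\beta$ real in the second inequality,
\[
|w_g(s;\beta)|\leq\ms{B}^{|s|}\frac{(2g)!}{\ms{A}^{2g}}\,,
\qquad\quad
\bigg|\langle W_s\rangle-\sum_{g<h}\frac{w_g(s;\beta)}{N^{2g}}\bigg|\leq\ms{B}^{|s|}\frac{(2h)!}{(\ms{A}N)^{2h}}\,.
\]
\end{theorem}

\begin{proof}
Let $\theta=|\beta|/\beta_1\leq1/(2\ee^4)$ and recall that $M_k=|s|+4k+1$. From $M_k^{2h}\leq(2h)!\,\ee^{M_k}$ we get
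\begin{equation}\label{eq:sum}
\sum_{k\geq0}\theta^kM_k^{2h}\leq2\,\ee^{|s|+1}(2h)!\,.
\end{equation}
Note also that $6\ee\leq3^{|s|}$, since $|s|\geq4$. The convergence and the first inequality now follow from \eqref{eq:ampl}.

For the second inequality, put $\tau_k=(2RM_k/N)^2$ and let $k_*\geq0$ be the least integer with $\tau_{k_*}>1$. We claim that $|r_{k_*}(s)|\leq Q^{|s|}\theta^{k_*}$. If $k_*=0$, this follows from $|\langle W_s\rangle|\leq1$. Otherwise $N\geq2RM_0\geq10R$, so $RM_{k_*}\leq N/2+4R<N$, and Proposition~\ref{prop:finiteN} applies with $M=M_{k_*}$.

The quantity to be estimated equals
\[
r_{k_*}(s)+\sum_{k<k_*}\sum_{g\geq h}\frac{w_{k,g}(s)\beta^k}{N^{2g}}-\sum_{k\geq k_*}\sum_{g<h}\frac{w_{k,g}(s)\beta^k}{N^{2g}}\,.
\]
By \eqref{eq:ampl}, each summand has absolute value at most $Q^{|s|}\theta^k4^{-g}\tau_k^g$. In both double sums we have $\tau_k^g\leq\tau_k^h$, and also $1\leq\tau_{k_*}^h$. The total is therefore at most $3Q^{|s|}\sum_k\theta^k\tau_k^h$, and \eqref{eq:sum} finishes the proof.
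\end{proof}

\subsection{Free energies}
\begin{corollary}\label{cor:free}
The functions $F_g$ are holomorphic for $|\beta|<\beta_0$ and satisfy \eqref{eq:main:up}. Their derivatives $F_g'$ also satisfy the first inequality in \eqref{eq:main:up}.
\end{corollary}

\begin{proof}
Each $w_{k,g}(p)$ stabilises as $L\to\infty$, and the bound \eqref{eq:ampl} does not depend on $L$. Hence $d(d-1)w_g(p;\beta)$ converges to $F_g'(\beta)$ uniformly on the disc. We apply Theorem~\ref{thm:loops} to $s=(p)$, integrate from $0$ to $\beta$ using \eqref{eq:deriv}, and let $L\to\infty$.
\end{proof}

For the lower bound we need the following facts from potential theory \cite[Sections~3.4 and~3.5]{Ran95}. Let $(v_n)$ be non-positive subharmonic functions on a disc, and let $v=\limsup v_n$. If $v\equiv-\infty$, then $v_n\to-\infty$ uniformly on compact sets (Hartogs' lemma). Otherwise, $v$ agrees outside a polar set with a subharmonic function which is not identically $-\infty$ (Brelot--Cartan theorem). Such a function is finite outside a polar set, and therefore so is $v$.

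\begin{theorem}\label{thm:lower}
Let $d\geq3$. For every $\beta$ in the disc $|\beta|<\beta_0$ outside a polar set, \eqref{eq:main:low} holds for some $\kappa>0$. The same is true with $F_g'$ in place of $F_g$.
\end{theorem}

\begin{proof}
For each $m\geq3$, choose a genus $g$ as in Proposition~\ref{prop:lower}. These genera form an infinite set $\mc{G}$, because $g>k=6m$. They satisfy $k\geq g/(3\log g)$. Since $\beta_0<1$, Cauchy's inequality gives
\begin{equation}\label{eq:circle}
\max_{|\beta|=\beta_0/2}|F_g(\beta)|\geq\Big(\frac{\beta_0}2\Big)^k|F_{k,g}|\geq\Big(\frac{\beta_0}{2\ee^5}\Big)^g\Big(\frac{g}{27\log g}\Big)^{2g}\,.
\end{equation}
For $g\in\mc{G}$, consider the subharmonic function
\[
v_g(\beta)\coloneqq\frac1{g\log\log g}\,\log\frac{\ms{A}^{2g}\,|F_g(\beta)|}{\ms{S}\,(2g)!}\,.
\]
It is non-positive by Corollary~\ref{cor:free}. By \eqref{eq:circle} and $(2g)!\leq(2g)^{2g}$, its maximum on the circle $|\beta|=\beta_0/2$ is at least $-2-o(1)$. So $v_g$ does not tend to $-\infty$ uniformly on compact sets, and $\limsup_{g\in\mc{G}}v_g(\beta)$ is finite outside a polar set. For such $\beta$ there exists $\kappa>0$ with $v_g(\beta)\geq-\kappa$ for infinitely many $g$. As $\ms{A}\leq1\leq\ms{S}$, this implies \eqref{eq:main:low}.

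The coefficient of $\beta^{k-1}$ in $F_g'$ is $kF_{k,g}$. Hence $F'_g$ also satisfies \eqref{eq:circle}, and the same argument applies.
\end{proof}

Since $\log\,(2g)!\sim2g\log g$, the last two assertions of the main theorem follow from \eqref{eq:main:up} and \eqref{eq:main:low}.

\section{Examples of applications}

\textbf{The mean plaquette.}
The genus-$g$ coefficient of $\langle W_p\rangle$ in infinite volume is $F_g'(\beta)/(d(d-1))$. By Theorem~\ref{thm:lower}, for $d\geq3$ and almost every real $\beta$ with $|\beta|<\beta_0$, the $1/N$ expansion of this Wilson loop diverges for every $N$, with the same Gevrey index as the free energy.

\textbf{Optimal truncation.}
Take $h=\lfloor\ms{A}N/(2\ee)\rfloor$ in Theorem~\ref{thm:loops} and use $(2h)!\leq(2h)^{2h}$. Uniformly in the volume and in real $\beta$ with $|\beta|\leq\beta_0$,
\[
\bigg|\langle W_s\rangle-\sum_{g<h}\frac{w_g(s;\beta)}{N^{2g}}\bigg|\leq\ms{B}^{|s|}\,\ee^{2-\ms{A}N/\ee}\,.
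\]
The scale $\ee^{-cN}$ is the one that \cite{She91} associates with non-perturbative effects in a closed string theory of coupling $1/N$.

\textbf{Dimension two.}
Each edge lies in exactly two faces, so an admissible weight is constant. For $L^2>k$, only $\nn=0$ contributes to \eqref{eq:Hermite} up to order $\beta^k$. We recover $F_0=\beta^2$ and $F_g=0$ for $g\geq1$, in agreement with \cite{GW80,Gol80}. The assumption $d\geq3$ in the main theorem is therefore necessary.

\textbf{Low orders.}
A non-zero admissible weight has an edge of load at least two. By Lemma~\ref{lem:iso} it satisfies $|\nn|\geq6$, with equality only for cubes. Formula \eqref{eq:cube}, which also holds for $m=1$, gives $I_{\mathbf{1}_\Gamma}=2N^{-4}$. This yields the classical first terms \cite{DZ83}
\[
F_0(\beta)=\binom d2\beta^2+2\binom d3\beta^6+\cdots\,.
\]
For $m=2$, the polynomial $H_2(y)=y^2/2-1$ contains the adjoint character with coefficient $1$. It also contains the symmetric and exterior squares of $V$ and $V^*$, each with coefficient $\frac12$. Thus
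\[
I_{2\cdot\mathbf{1}_\Gamma}(N)=\frac1{2N^4(N-1)^4}+\frac1{2N^4(N+1)^4}+\frac1{(N^2-1)^4}\,.
\]
For $d\geq3$, the first pole away from $N=0$ therefore appears at order $\beta^{12}$, where $a_{12}(N)\sim\frac9{16}\binom d3(N-1)^{-4}$ as $N\to1$.

\end{document}
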